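\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\bE}{\mathbb E}
\newcommand{\bC}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fL}{\mathfrak L}
\newcommand{\fg}{\mathfrak g}
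\newcommand{\sfw}{\mathsf w}
\newcommand{\ri}{\mathrm i}
\newcommand{\rd}{\mathrm d}
\newcommand{\id}{\mathrm{id}}
\newcommand{\rc}{\mathrm{rc}}
\newcommand{\Sine}{\mathrm{Sine}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\OO}{O}
\DeclareMathOperator{\oo}{o}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Wigner--Dyson Statistics from Few Random Parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a Gaussian linear combination of $N\times N$ Hermitian matrices has the bulk local statistics of its Dyson class, provided that the matrices form a strong quantum expander and are far from commuting. The number of random coefficients may be as small as $\exp((\log N)^{6/7})$, which is below every power of $N$.

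The method shows that the Sachdev--Ye--Kitaev model with $n$ Majorana fermions and interaction order $n^{24/25}\le q\le n/2$, $q\in4\mathbb N$, has GOE, GUE or GSE level statistics according to $n$ modulo $8$. It also covers sparse sums of Pauli strings, and sums of random elements in any large irreducible representation of a compact group. The proof carries the expansion property down the spectral scales until the microscopic loop equations can be verified.
\end{abstract}

\tableofcontents

\section{Introduction}

Wigner introduced random matrices to describe the energy levels of heavy nuclei. A many-body Hamiltonian, however, is specified by far fewer numbers than the dimension $N$ of its Hilbert space. Random models with this feature include the embedded ensembles of nuclear physics \cite{FW,BF} and the Sachdev--Ye--Kitaev (SYK) model \cite{SY,Kit}. They have the form
\begin{equation}\label{e:model}
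H=\sum_{i=1}^M\xi_iA_i,
\end{equation}
where the $A_i$ are fixed Hermitian matrices, the $\xi_i$ are independent standard real Gaussian variables, and $M\ll N$. Simulations of the SYK model display Wigner--Dyson statistics on the scale of the level spacing \cite{YLX,GV,Cot}, and a field-theoretic derivation is given in \cite{AB}. The same statistics are observed for sums of a few group elements in a large irreducible representation \cite{GJS}.

Existing proofs of bulk universality use much more randomness. The dynamical method \cite{EY} relies on a Gaussian component of dimension comparable to $N^2$. For correlated matrices, such a component comes from a lower bound on the covariance \cite{EKS}. A second method, due to Bourgade and Huang \cite{BH}, identifies the limit by its loop equations and needs no Gaussian component. It has been applied to sparse Erd\H{o}s--R\'enyi graphs \cite{HK} and to random regular graphs of fixed degree \cite{HHW}; see also \cite{OAI}. These graphs still have at least of order $N$ random edges. For $M\ll N$, the rigorous results that we know of concern scales far above the level spacing, such as the density of states and the norm \cite{ES,FTW,BBH,CDBBT}.

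This paper proves bulk universality for \eqref{e:model} under deterministic conditions on the $A_i$ that allow $M=N^{\oo(1)}$. The obstacle is easy to locate. The self-energy $\sum_iA_i(H-z)^{-1}A_i$ is an average of only $M$ terms, and in our main examples it is not close to a scalar once $\Im z\ll1/M$. The usual route to a local law therefore stops near the scale $1/M$, whereas the loop equations are needed at the scale $1/N$. We show that the $A_i$, compressed to a narrow spectral window of $H$ and rescaled, satisfy the original hypotheses again. The same $M$ directions of randomness can then be used at every scale.

\subsection{Main results}

Let $\beta\in\{1,2,4\}$ and put $\sigma_1=1$, $\sigma_2=0$, $\sigma_4=-1$. For $\beta\in\{1,4\}$, fix an antiunitary $\cT$ on $\bC^N$ with $\cT^2=\sigma_\beta$, and write $B^\sharp=\cT B^*\cT^{-1}$. A Hermitian matrix is \emph{of class $\beta$} if $B^\sharp=B$. Every Hermitian matrix is of class $2$. With $\tau=N^{-1}\Tr$, the Gaussian ensemble $W$ of class $\beta$ is normalized by
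\begin{equation}\label{e:wick}
\bE[WBW]=\tau(B)+\frac{\sigma_\beta}NB^\sharp,\qquad
\bE[\Tr(WB)\Tr(WB')]=\tau(BB')+\sigma_\beta^2\,\tau(B^\sharp B').
\end{equation}
We list the eigenvalues as $\lambda_1,\dots,\lambda_{N_\beta}$. Here $N_1=N_2=N$, and $N_4=N/2$ because each Kramers pair is counted once. Let $\varrho$ be the semicircle density on $[-2,2]$, and let $\Sine_\beta$ have intensity $1/\pi$.

\begin{definition}\label{d:stat}
A sequence of random matrices of class $\beta$ \emph{has $\Sine_\beta$ statistics} if, for every compact interval $I\subset(-2,2)$ of positive length and every bounded vaguely continuous function $\Psi$ of a point configuration,
\[
\frac1{|I|}\int_I\Psi\Big(\sum_k\delta_{\pi\varrho(E)N_\beta(\lambda_k-E)}\Big)\rd E\longrightarrow\bE\,\Psi(\Sine_\beta)\qquad\text{in probability.}
\]
\end{definition}

This is a statement about the spectrum of one typical sample. Throughout the paper we set
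\[
\varepsilon:=(\log N)^{-1/6},\qquad\text{so that}\qquad N^{-\varepsilon}=\exp\big(-(\log N)^{5/6}\big).
\]

\begin{assumption}\label{a:main}
The deterministic matrices $A_1,\dots,A_M$ are of class $\beta$ and satisfy the following conditions, where $\|\cdot\|_2$ is the Hilbert--Schmidt norm.
\begin{enumerate}
\item[\textup{(i)}] \textup{(Expansion)} We have $\|\sum_iA_i^2-1\|\le N^{-\varepsilon}$, and $\|\sum_iA_iBA_i-\tau(B)\|_2\le N^{-\varepsilon}\|B\|_2$ for all $B$.
\item[\textup{(ii)}] \textup{(Noncommutativity)} The block matrix whose $(i,j)$ block is $A_jA_i$ has norm at most $N^{-\varepsilon}$.
\item[\textup{(iii)}] \textup{(Broken time reversal)} If $\beta=2$, then $\|\sum_iA_i\otimes A_i\|\le N^{-\varepsilon}$.
\end{enumerate}
\end{assumption}

Condition (i) says that the family is a quantum expander \cite{Has}. The norm in (ii) equals $\|\sum_iA_i^2\|$ when the matrices commute.

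\begin{theorem}\label{t:main}
Under Assumption \ref{a:main}, the matrix \eqref{e:model} has $\Sine_\beta$ statistics.
\end{theorem}

A small sample from a bounded isotropic distribution satisfies the assumption.

\begin{corollary}\label{c:sample}
Let $B_1,\dots,B_M$ be independent copies of a random matrix $B$ of class $\beta$, with $\|B\|\le2$ and $\bE[B\otimes B]=\bE[W\otimes W]$. If $\exp((\log N)^{6/7})\le M\le N^2$, then the matrices $A_i=B_i/\sqrt M$ satisfy Assumption \ref{a:main} with probability $1-\oo(1)$, and \eqref{e:model} has $\Sine_\beta$ statistics. This applies in the following cases.
\begin{enumerate}
\item[\textup{(a)}] $B$ is a uniformly chosen Pauli string on $n$ qubits, $N=2^n$ and $\beta=2$.
\item[\textup{(b)}] $B=(U+U^*)/\sqrt2$, where $U$ is the image of a Haar element of any compact or finite group in an irreducible unitary representation of dimension $N$. Here $\beta=1,2,4$ for representations of real, complex and quaternionic type, respectively.
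\end{enumerate}
\end{corollary}

We turn to the SYK model. Let $n$ be even, and let $\chi_1,\dots,\chi_n$ be anticommuting Hermitian involutions on $\bC^{2^{n/2}}$. Write $\chi_S$ for their ordered product over $S\subset\{1,\dots,n\}$. For $q\in4\mathbb N$, set
\[
H_{\rm SYK}=\binom nq^{-1/2}\sum_{|S|=q}\xi_S\chi_S .
\]
This operator preserves the two eigenspaces $\cH_\pm$ of $\chi_1\cdots\chi_n$, which have dimension $N=2^{n/2-1}$.

\begin{theorem}\label{t:syk}
Let $q\in4\mathbb N$ and $n^{24/25}\le q\le n/2$, and let $n\to\infty$ in a fixed residue class modulo $8$. The restriction of $H_{\rm SYK}$ to either of $\cH_\pm$ has $\Sine_\beta$ statistics, with $\beta=1$ for $n\equiv0$, $\beta=2$ for $n\equiv2,6$, and $\beta=4$ for $n\equiv4$.
\end{theorem}

For $q=\oo(n)$ this model has $N^{\oo(1)}$ couplings. To our knowledge, Theorem \ref{t:syk} is the first proof of the level statistics predicted in \cite{YLX} for any range of $q$.

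The exponents $6/7$ and $24/25$ have not been optimized. The method does not reach polylogarithmic $M$, and it says nothing about fixed $q$. We leave these cases as a conjecture.

\begin{conjecture}
The matrices in Corollary \ref{c:sample} have $\Sine_\beta$ statistics for $M\ge(\log N)^C$, with $C$ an absolute constant. Theorem \ref{t:syk} holds for each fixed $q\in4\mathbb N$, with $\varrho$ replaced by the Gaussian density.
\end{conjecture}

\subsection{Proof ideas}

Since the coefficients are Gaussian, $H$ is a sum of independent matrices $\sqrt{s_j}\sum_i\xi_i^{(j)}A_i$, with $s_j$ decreasing geometrically at a ratio $\theta$. The $j$-th summand takes us from a spectral scale $\eta\approx s_j$ to the scale $\theta\eta$. We take $1/\theta$ so small that its powers are harmless in error terms. There are three steps.

\medskip\noindent
\emph{Step 1: noncommutativity persists.} Let $a_i$ be the compression of $A_i$ to a window of width $\eta$, multiplied by $\eta^{-1/2}$, and let $\fg$ be the correspondingly weighted resolvent. The block matrix $\cZ(\fg)=[a_j\fg a_i]_{i,j}$ controls the fluctuation of the self-energy $\cS(\fg)=\sum_ia_i\fg a_i$. The main observation is that the variance of $\cZ(\fg)$ is in turn obtained by applying $\cS$ to $\fg\cZ(\fg)\cZ(\fg)^*\fg^*$. Up to a small partial trace, an expander contracts Schatten norms. The fluctuation of $\cZ(\fg)$ is therefore much smaller than $\cZ(\fg)$ itself, and we obtain a closed system of linear inequalities.

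\medskip\noindent
\emph{Step 2: expansion persists, and the covariance approaches that of $W$.} Passing to a smaller window could multiply the expansion parameter by $1/\theta$. But the new window is in generic position with respect to the poorly mixing directions, so these gain a factor $\sqrt\theta$ instead. The distance between the covariance of $\sum_i\xi_ia_i$ and that of the Gaussian ensemble contracts in a similar way. The scalar part of $a_i$ does not contract. It only translates the spectrum, and we subtract it at each scale.

\medskip\noindent
\emph{Step 3: loop equations.} At the last scale the two covariances nearly agree. One integration by parts, jointly in the coefficients and in the energy, gives the approximate loop equations. The criterion of \cite{BH} then identifies the limit.

\medskip
Several ingredients come from earlier work. The control of crossing terms by a noncommutativity parameter is due to Tropp \cite{Tro18} and to Bandeira, Boedihardjo and van Handel \cite{BBH}, on the global scale. Gaining spectral resolution by adding a Gaussian increment is the method of characteristics \cite{Pas,SW}. The noncommutative Khintchine inequality is applied to weak random perturbations in \cite{BDH}. Improved two-resolvent bounds for centered observables appear in the work on eigenstate thermalization \cite{CES}, and their relevance to the loop equations is pointed out in \cite{BH}. What is new here is a set of estimates that reproduces itself from one scale to the next.

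\subsection*{Outline of the paper.}
Section \ref{s:app} states a criterion for universality in terms of estimates at a single scale, and derives the main results from it. Section \ref{s:loop} proves the criterion through the loop equations, assuming a proposition that passes from one scale to the next. That proposition is proved in Section \ref{s:step}. The initial estimates for the SYK model are in Section \ref{s:syk}.

\subsection*{Notation.}
We write $\|\cdot\|_r$ for the unnormalized Schatten norms, $\|\cdot\|=\|\cdot\|_\infty$, and $|\cdot|$ for the Euclidean norm of a vector. Matrices carry the inner product $(B,B')=\Tr B^*B'$. Linear maps on matrices carry the associated operator norm, unless a subscript $r\to r$ is shown. The \emph{row norm} of a family $(B_l)$ is $\|(\sum_lB_lB_l^*)^{1/2}\|_r$, and $\|(B_l)\|_{r,\rc}$ is the larger of the row norms of $(B_l)$ and $(B_l^*)$.

The Stieltjes transform of the semicircle law of variance $t$ is $m_t$, with $m_0(z)=-1/z$. It satisfies $m_{t+s}(z)=m_t(z+sm_{t+s}(z))$. An event holds \emph{with overwhelming probability} if its complement has probability $\OO(N^{-C})$ for every $C$. All our conditions are invariant under orthogonal transformations of the index $i$, so we may and do assume $M\le N^3$.

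\section{Applications}\label{s:app}

\subsection{A criterion at one scale}

Let $D$ be a large absolute constant. For $(\log N)^{-2/11}\le\kappa\le\varepsilon/1000$, set
\[
p=10/\kappa,\qquad \nu=N^{-\kappa/p},\qquad\theta=\nu^{1/(10D)},\qquad\fL=(\log N)^{300D/\kappa^2}.
\]
Scales will be indexed by $0\le j\le101D/\kappa^2$. Since $\kappa^5\log N\gg\log\log N$, for every fixed $C$ and large $N$ we have
\[
(\log N)^{2j+2}\le\fL,\qquad\fL^C\le\theta^{-1},\qquad\fL^{Dj}\le N^\kappa,\qquad\theta^{-10D}\le N^{\kappa/10}.
\]
We write $X\lesssim Y$ if $|X|\le\fL^CY$. Here and in $\theta^{-C}$, the exponent $C$ is an absolute constant \emph{that does not depend on $D$}.

Let $H$ be a matrix of class $\beta$ and let $z_0=E+\ri\eta$, $\eta>0$. The \emph{frame} of $H$ at $z_0$ consists of the following objects. First,
\[
K=N\eta,\qquad\Theta=\eta|H-z_0|^{-1},\qquad\av B=\frac{\Tr\Theta B}K,\qquad\Pi B=B-\frac{\av B}{\av\Theta}\Theta .
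\]
The weight $0<\Theta\le1$ is a soft projection onto about $K$ eigenvectors, and $\Pi$ is the orthogonal projection onto $\Theta^\perp$. Next, with $c_i=\Tr\Theta^2A_i/\Tr\Theta^2$, we put
\begin{gather*}
a_i=\Pi\big(\eta^{-1/2}\Theta^{1/2}A_i\Theta^{1/2}\big)=\eta^{-1/2}\Theta^{1/2}(A_i-c_i)\Theta^{1/2},\\
\sfw=\Pi\big(\eta^{-1/2}\Theta^{1/2}W\Theta^{1/2}\big),\qquad g(z)=\eta\,\Theta^{-1}(H-z)^{-1}.
\end{gather*}
Note that $\av{g(z)}=\tau((H-z)^{-1})$ and $\Im g(z_0)=\Theta$. Finally,
\begin{gather*}
\cS(B)=\sum_ia_iBa_i,\qquad\cZ(B)=[a_kBa_i]_{i,k},\qquad\mu(z)=\frac{\av{\cS g(z)}}{\av\Theta},\\
v=\frac{\av{\cS\Theta}}{\av\Theta^2}=\frac{\Im\mu(z_0)}{\av\Theta},\qquad R=\sum_ia_i\otimes a_i-v\,\bE_W[\sfw\otimes\sfw].
\end{gather*}
In $\cZ(B)$ the row index is $i$. We have $\cZ(B)^*=\cZ(B^*)$.

\begin{definition}[Regularity]\label{d:reg}
Put
\[
\gamma=\fL^{Dj}\big(N^{-\varepsilon/4}+N^{6\kappa}K^{-2}\big),\qquad b=N^\kappa\sqrt\gamma,\qquad\delta=\theta^{-D}b.
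\]
We call $H$ \emph{$(t,j)$-regular at scale $\eta$ on $I$} if the following holds for the frame at every $z_0\in I+\ri\eta$, and for every $z$ in $\cD=\{|\Re z-E|\le\eta,\ \theta\eta\le\Im z\le\eta\}$.
\begin{enumerate}
\item[\textup{(R1)}] Each of $\|H\|$, $\|\cS(1)\|$ and $\av1$ is at most $(\log N)^{2j+2}$.
\item[\textup{(R2)}] $|\av{g(z)}-m_t(z)|+|\mu(z)-m_t(z)|\le\theta^{-D}\delta$, and $|c|\le b$.
\item[\textup{(R3)}] $\|\cZ(g(z))\|_p\le b$ and $\|\Pi\cS g(z)\|_p\le\delta$.
\item[\textup{(R4)}] $\|\Pi\cS\|\le\delta$. If $\beta=2$, then also $\|\sum_ia_i\otimes a_i\|\le\delta$.
\item[\textup{(R5)}] $\|R\|_2\le K\gamma$.
\end{enumerate}
\end{definition}

We only use scales with $K\ge N^{100\kappa}$. For these, $\theta^{-D}\delta\le N^{-50\kappa}$.

\begin{theorem}\label{t:crit}
Let the $A_i$ be of class $\beta$, with $\|\sum_iA_i^2\|\le2$. Suppose that one of the following holds for every $\kappa$ as above and every compact interval $I\subset(-2,2)$.
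\begin{enumerate}
\item[\textup{(a)}] The zero matrix is $(0,0)$-regular at scale $\fL^3$ on $I$.
\item[\textup{(b)}] With overwhelming probability, the matrix \eqref{e:model} is $(1,0)$-regular at scale $N^{-\varepsilon}$ on $I$.
\end{enumerate}
Then the matrix \eqref{e:model} has $\Sine_\beta$ statistics.
\end{theorem}

\subsection{Quantum expanders}

\begin{proof}[Proof of Theorem \ref{t:main}]
We check (a). For $H=0$ and $\eta=\fL^3$, the matrices $\Theta$ and $g(z)$ are scalars, with $1/2\le\Theta\le1$ and $|g(z)|\le2/\theta$. Moreover $c_i=\tau(A_i)$ and $\mu(z)=m_0(z)\sum_i\tau((A_i-c_i)^2)$.

The Gram matrix $\Gamma=[\tau(A_iA_k)]$ is the normalized partial trace of the matrix in Assumption \ref{a:main}(ii). Hence $\|\Gamma\|\le N^{-\varepsilon}$, and $cc^\top\le\Gamma$ gives $|c|\le N^{-\varepsilon/2}$. By Assumption \ref{a:main}, (R1) holds and all left-hand sides in (R2)--(R4) are $\lesssim\theta^{-1}N^{4/p}N^{-\varepsilon/2}$. They are thus smaller than $b\ge N^{\kappa-\varepsilon/8}$. Finally $\Tr\Gamma\le2$, so $\|R\|_2\lesssim N\|\Gamma\|_2+1\lesssim N^{1-\varepsilon/2}$. This gives (R5).
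\end{proof}

\begin{proof}[Proof of Corollary \ref{c:sample}]
The matrices $\sum_iA_i^2$, $\sum_iA_i\otimes A_i^\top$ and $\sum_iA_i\otimes A_i$ are averages of $M$ bounded independent matrices, and the second one represents the map $X\mapsto\sum_iA_iXA_i$. By the matrix Bernstein inequality \cite{Tro12}, they are within $M^{-1/2}\log N$ of their means with overwhelming probability. Together with \eqref{e:wick}, this proves (i) and (iii).

For (ii) we use the matrix Chernoff bound \cite{Tro12}. For independent $0\le X_i\le x$ of polynomial dimension, it gives $\|\sum X_i\|\le2\|\sum\bE X_i\|+x(\log N)^2$ with overwhelming probability. Applied to the rank-one maps $X\mapsto\tau(B_iX)B_i$, it shows that $\|[\tau(B_kB_{k'})]\|\le C(\log N)^2$.

Let $U,U'$ be disjoint sets of indices, and condition on $(B_k)_{k\in U'}$. The block rows $\rho_i=(B_kB_i)_{k\in U'}$, $i\in U$, are independent and satisfy $\|\rho_i\|^2\le16M$. By \eqref{e:wick},
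\[
\bE[\rho_i^*\rho_i]=\big[\tau(B_kB_{k'})+\sigma_\beta B_{k'}B_k/N\big]_{k,k'},
\]
which has norm at most $C(\log N)^2+4M/N$. Thus the $U\times U'$ submatrix of $[A_kA_i]_{i,k}$ has norm at most $C(M^{-1/2}+N^{-1/2})\log N$. By repeated halving of the index set, the off-diagonal part of $[A_kA_i]_{i,k}$ is a sum of $\OO(\log M)$ direct sums of such submatrices. The diagonal part has norm at most $4/M$. This proves (ii).

In cases (a) and (b), the covariance condition follows from the orthogonality of the Pauli basis and from Schur orthogonality, respectively.
\end{proof}

\subsection{The Sachdev--Ye--Kitaev model}

We recall the symmetry classification from \cite{YLX,Cot}. For $q\in4\mathbb N$ there is an antiunitary $\cT$ that commutes with all $\chi_S$, $|S|=q$. If $n\equiv0$ or $4$ modulo $8$, it preserves $\cH_\pm$ and its square is $1$ or $-1$, respectively. Otherwise it exchanges $\cH_+$ and $\cH_-$. The restricted matrices $A_S=\binom nq^{-1/2}\chi_S$ are therefore of the class stated in Theorem \ref{t:syk}.

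Assumption \ref{a:main}(i) fails for this family, because short strings mix slowly. Theorem \ref{t:syk} follows instead from the next proposition, whose proof is postponed to Section \ref{s:syk}.

\begin{proposition}\label{p:syk}
In the setting of Theorem \ref{t:syk}, condition \textup{(b)} of Theorem \ref{t:crit} holds.
\end{proposition}

\section{Bulk loop equations}\label{s:loop}

In this section we prove Theorem \ref{t:crit} from two inputs. The first is a special case of the convergence criterion of Bourgade and Huang.

\begin{theorem}[{\cite[Theorem 1.9]{BH}}]\label{t:BH}
Let $\beta>0$ be rational. Let $s_N(w)=b_N+\sum_k(x_k-w)^{-1}$, where $b_N\in\bR$ and $(x_k)$ is a random configuration of at most $N$ real points. Suppose that for every $r\ge1$, uniformly for $w_1,\dots,w_r$ in compact subsets of $\bC\setminus\bR$,
\begin{multline}\label{e:loop}
\bE\Big[\Big(\frac{2-\beta}\beta s_N'(w_1)+s_N(w_1)^2+1\Big)\prod_{k=2}^rs_N(w_k)\Big]\\
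+\frac2\beta\sum_{k=2}^r\bE\Big[\partial_{w_k}\frac{s_N(w_1)-s_N(w_k)}{w_1-w_k}\prod_{l\ne1,k}s_N(w_l)\Big]
=\oo(1)\Big(1+\bE\max_k|s_N(w_k)|^{r+1}\Big).
\end{multline}
Then $\sum_k\delta_{x_k}$ converges in distribution to $\Sine_\beta$ for the vague topology.
\end{theorem}

The second input is proved in Section \ref{s:step}.

\begin{proposition}[Propagation of regularity]\label{p:step}
Assume $\|\sum_iA_i^2\|\le2$. Let $H$ be deterministic and $(t,j)$-regular at scale $\eta$ on an interval $I$ contained in a fixed compact subset of $(-2,2)$. Suppose that either $(H,t,\eta)=(0,0,\fL^3)$, or $1\le t\le2$ and $N^{-1+101\kappa}\le\eta\le1$. Put $s=\fL^{-3}\eta$. Then, with overwhelming probability, $H+\sqrt s\sum_i\xi_iA_i$ is $(t+s,j+1)$-regular at scale $\theta\eta$ on the interval $I$ shortened by $N^{-\kappa}$ at each end.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t:crit}]
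\emph{Step 1. Iteration.} Start from (a) or (b), and apply Proposition \ref{p:step} with independent increments until $N^{100\kappa}\le K\le N^{101\kappa}$. This takes at most $101D/\kappa^2$ steps and shortens $I$ by $\oo(1)$. The resulting matrix has the law of $\sqrt t$ times \eqref{e:model}, where $t=1+\oo(1)$. Such a dilation does not affect Definition \ref{d:stat}.

We take $\kappa=\varepsilon/1000$ and write the final matrix as $H=\sum_i\xi_iA_i$, where the $\xi_i$ now have variance $t$. At the final scale $\eta$,
\begin{equation}\label{e:final}
\gamma\le K^{-1.9},\qquad\theta^{-D}\delta+\|R\|_2+|v-1|=\OO(K^{-0.9}).
\end{equation}
We also run the iteration with $\kappa_1=(\log N)^{-2/11}=\oo(\kappa)$. By (R2), every bulk interval of length $1/N$ then contains at most $CN^{101\kappa_1}=K^{\oo(1)}$ eigenvalues. Writing $G(z)=(H-z)^{-1}$ and $m(z)=\tau(G(z))$, we obtain
\begin{equation}\label{e:apriori}
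\tau|G(z)|\le K^{\oo(1)},\qquad\tau|G(z)|^2\le NK^{\oo(1)}
\end{equation}
for $\Re z$ in the bulk and $N|\Im z|$ bounded below. These estimates hold with overwhelming probability. All quantities below are polynomially bounded in $N$ and $|\xi|$, so the exceptional event can be ignored.

\medskip\noindent
\emph{Step 2. Integration by parts.} Let $E_0=E_0(N)$ stay in a compact subset of $(-2,2)$, and put $\varrho_0=\varrho(E_0)$. Independently of $H$, choose $E$ with a smooth bump density $\phi$ of width $1/\log N$ around $E_0$, and choose $e$ uniformly in $[0,\eta]$. Set
\[
s_N(w)=\frac1{\pi\varrho_0}\Big(m\Big(E+e+\frac w{\pi\varrho_0N_\beta}\Big)+\frac{E_0}2\Big),\qquad z_k=E+e+\frac{w_k}{\pi\varrho_0N_\beta},\qquad z_0=E+\ri\eta .
\]
We use the frame at $z_0$, which does not depend on $e$. Write
\[
G_k=G(z_k),\qquad P=\Im G_0,\qquad F=G_1-G_0,\qquad\Delta=\tau(F),\qquad\hat A_i=A_i-c_i .
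\]
Here $c_i=\Tr PA_i/\Tr P$ is a smooth function of $(\xi,E)$. The vector field $\nabla_i=\partial_{\xi_i}+c_i\partial_E$ satisfies $\nabla_i(H-E)=\hat A_i$. With $V_i=\tau(F\hat A_i)$ and $\Phi=\prod_{k\ge2}s_N(w_k)$, integration by parts in $(\xi,E)$ gives
\begin{equation}\label{e:ibp}
\bE\sum_i\big[\Phi\nabla_iV_i+V_i\nabla_i\Phi\big]=\bE\Big[\Phi\sum_iV_i\Big(\frac{\xi_i}t-\partial_Ec_i-c_i\frac{\phi'}\phi\Big)\Big].
\end{equation}

Let $f=\eta\Theta^{-1}F$ and $h_k=\eta\Theta^{-1}G_k^2/N$ for $k\geq 2$. Both are functions of $H$, bounded in modulus by $C\eta|H-z_1|^{-1}$. Hence \eqref{e:apriori} gives
\begin{equation}\label{e:fnorm}
\|f\|_1+\|f\|_2+\|h_k\|_2\le K^{1+\oo(1)}.
\end{equation}

We show that the right-hand side of \eqref{e:ibp} is $\oo(1)$. We have $\sum_i\xi_ic_i=\Tr PH/\Tr P=E+\OO(\eta)$, and therefore
\[
\sum_i\xi_iV_i=(z_1-E)m(z_1)-\ri\eta\,m(z_0)+\OO(\eta|\Delta|)=\OO(\eta K^{\oo(1)}).
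\]
Next, (R5) and \eqref{e:wick} give $\sum_i|\Tr a_iB|^2\le CK\gamma\|B\|_2^2$ for all $B$. Since $V_i=\sqrt\eta\,\Tr(fa_i)/K$, we get $|V|\le K^{\oo(1)}\sqrt{\gamma K\eta}$. Since $\partial_Ec_i=\Tr(\hat A_i\partial_EP)/\Tr P$ and $|\partial_EP|\le\Theta^2/\eta^2$, we get $|\partial_Ec|\le C\sqrt{\gamma/\eta}$. The last two terms in \eqref{e:ibp} therefore contribute at most $K^{\oo(1)}(\gamma\sqrt K+\sqrt{\gamma K\eta}\log N)=\oo(1)$.

\medskip\noindent
\emph{Step 3. Replacing the covariance.} We write $X\simeq Y$ if $\bE|X-Y|\le K^{-1/3}$. Such errors remain negligible after multiplication by a bounded number of factors $s_N(w_k)$. Put $\zeta=\Tr PW/\Tr P$ and $\hat W=W-\zeta$. We claim that
\begin{equation}\label{e:replace}
\begin{aligned}
\sum_i\tau(F\hat A_iF\hat A_i)&\simeq\bE_W\,\tau(F\hat WF\hat W),\\
\sum_i\tau(F\hat A_i)\tau(G_k^2\hat A_i)&\simeq\bE_W\,\tau(F\hat W)\tau(G_k^2\hat W).
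\end{aligned}
\end{equation}
The left-hand sides equal $K^{-1}\sum_i\Tr(fa_ifa_i)$ and $K^{-1}\sum_i\Tr(fa_i)\Tr(h_ka_i)$. Subtract $v$ times the right-hand sides, and work in an eigenbasis of $H$. What remains has the form $K^{-1}\sum_{x,y}f_xh_yR_{xy}$, where $h$ is $f$ or $h_k$ and the $R_{xy}$ are distinct entries of $R$. The average of $|f_x|^2$ over $e$ is at most $CK$, and $R$ does not depend on $e$. By Cauchy--Schwarz, \eqref{e:final} and \eqref{e:fnorm}, the average of the modulus of the remainder is at most
\[
K^{\oo(1)}\Big(\sum_{x,y}|R_{xy}|^2\,\bE_e|f_x|^2\Big)^{1/2}\le K^{-0.4+\oo(1)} .
\]

By \eqref{e:wick} and $\|P\|\le N/K$, we have $\bE_W\zeta^2\le C/(NK)$ and $|\bE_W\zeta\tau(BW)|\le C\tau|B|/(NK)$. By \eqref{e:apriori}, replacing $\hat W$ with $W$ in \eqref{e:replace} therefore costs $K^{-1+\oo(1)}$. In particular, the right-hand sides of \eqref{e:replace} are at most $K^{\oo(1)}$, so the factor $v$ can be dropped and the claim follows.

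We evaluate the Gaussian expectations by \eqref{e:wick}. Since $\|G_0\|\le N/K$, we may replace $F$ by $G_1$ in the terms that carry a factor $1/N$ or $1/N^2$. For each of the three values of $\beta$, this gives
\begin{align}
\sum_i\tau(F\hat A_iF\hat A_i)&\simeq\Delta^2+\frac{2-\beta}{\beta N_\beta}m'(z_1),\label{e:main1}\\
-\sum_iV_i\nabla_im(z_k)&\simeq\frac2{\beta N_\beta^2}\tau(G_1G_k^2)=\frac2{\beta N_\beta^2}\partial_{z_k}\frac{m(z_1)-m(z_k)}{z_1-z_k}.\label{e:main2}
\end{align}

\medskip\noindent
\emph{Step 4. The loop equations.} Differentiating $V_i$ gives
\[
-\sum_i\nabla_iV_i=\sum_i\tau(F\hat A_iF\hat A_i)+2\sum_i\tau(F\hat A_iG_0\hat A_i)+\Delta\sum_i\nabla_ic_i .
\]
The middle sum is $K^{-1}\Tr(f\cS g(z_0))\simeq\mu(z_0)\Delta$, by (R3) and \eqref{e:fnorm}. Differentiating the identity $\Tr P\hat A_i=0$ gives
\[
\sum_i\nabla_ic_i=-\frac{\Im\sum_i\Tr(G_0\hat A_iG_0\hat A_i)}{\Tr P}=-2\Re\mu(z_0).
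\]
Together with \eqref{e:main1}, this yields
\[
-\sum_i\nabla_iV_i\simeq\Delta^2+2\ri\Delta\Im\mu(z_0)+\frac{2-\beta}{\beta N_\beta}m'(z_1).
\]
By (R2), both $m(z_0)$ and $\mu(z_0)$ equal $-E_0/2+\ri\pi\varrho_0+\oo(1)$. Hence $\Delta=\pi\varrho_0(s_N(w_1)-\ri)+\oo(1)$, and the last right-hand side equals
\[
(\pi\varrho_0)^2\Big(s_N(w_1)^2+1+\frac{2-\beta}\beta s_N'(w_1)\Big)+\oo(1)(1+|s_N(w_1)|).
\]
Substituting this and \eqref{e:main2} into \eqref{e:ibp} proves \eqref{e:loop}.

\medskip\noindent
\emph{Step 5. A single sample.} By Theorem \ref{t:BH}, the rescaled spectrum around $E+e$ converges in distribution to $\Sine_\beta$. The sequence $E_0$ was arbitrary, and the uniform law on $I$ is within $\oo(1)$ in total variation of a mixture of the laws of $E+e$. Let $\mathsf P_N$ be the law, given $H$, of the configuration in Definition \ref{d:stat} at a uniform point of $I$. We have shown that $\bE\mathsf P_N\to\Sine_\beta$, so the random measures $\mathsf P_N$ are tight.

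A shift of the energy by $\OO(1/N)$ changes its law by $\oo(1)$. Every subsequential limit of $\mathsf P_N$ is therefore almost surely translation invariant, and its mean is $\Sine_\beta$. The process $\Sine_\beta$ is tail trivial \cite{AS}, hence ergodic, hence extremal among translation invariant laws. So the limit equals $\Sine_\beta$ almost surely.
\end{proof}

\section{Propagation of regularity}\label{s:step}

This section proves Proposition \ref{p:step}. We fix $E\in I$ and use the frame of $H$ at $z_0=E+\ri\eta$. By (R1) and (R2), the numbers $\|\cS(1)\|$, $\av1$, $\av\Theta^{-1}$ and $v$ are $\lesssim1$. Consequently $\|\Theta\|_2^2\le\|\Theta\|_1\lesssim K$, and $\|\Pi\|_{r\to r}\lesssim1$ for $r\ge2$.

\subsection{Preparatory estimates}

Let $\tn F_r$ denote the norm of the random variable $\|F\|_r$ in $L^{(\log N)^2}$. Suppose that $F$ is a smooth matrix function of $\xi$, of polynomial dimension and growth. The Maurey--Pisier inequality \cite{Pis} bounds $\tn{F-\bE F}_r$ by $\frac\pi2\tn{\sum_l\xi_l'\partial_lF}_r$, where $\xi'$ is an independent copy of $\xi$. The Kahane and noncommutative Khintchine inequalities \cite{Pis,LP}, applied in $\xi'$, then give
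\begin{equation}\label{e:poincare}
\tn{F-\bE F}_r\lesssim\tn{\,\|(\partial_lF)\|_{r,\rc}\,},\qquad2\le r\le\log N\ \text{ or }\ r=\infty .
\end{equation}
By Markov's inequality, $\|F\|_r\le3\tn F_r$ with overwhelming probability. We also use the Gaussian covariance identity
\begin{equation}\label{e:cov}
\bE[FF']-\bE F\,\bE F'=\int_0^1\sum_l\bE\big[\partial_lF(\xi)\,\partial_lF'(x\xi+\sqrt{1-x^2}\,\xi')\big]\rd x .
\end{equation}

\begin{lemma}\label{l:prep}
We have $\cS=v\av{\,\cdot\,}\Theta+\cS_0$, where $\|\id\otimes\cS_0\|_{r\to r}\lesssim\delta^{2/r}$ for $r\ge2$. For every matrix $B$,
\begin{gather}
\sum_i|\Tr a_iB|^2\lesssim K\gamma\|B\|_2^2,\label{e:gram}\\
\|\Pi\cS B\|_p+\|\cZ(B)\|_p\lesssim\nu\|B\|_p,\label{e:contract}\\
\|(\cS(Ba_lB))_l\|_{r,\rc}\lesssim\|B\|\,\|\cZ(B)\|_r,\label{e:dS}\\
\|(\cZ(Ba_lB))_l\|_{p,\rc}\lesssim\nu\|B\|\,\|\cZ(B)\|_p+N^{4/p}\sqrt\gamma\,\|B\|^2.\label{e:dZ}
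\end{gather}
\end{lemma}

\begin{proof}
The map $\cS$ is self-adjoint, and $(1-\Pi)\cS(1-\Pi)=v\av\cdot\Theta$. So (R4) gives $\|\cS_0\|\le2\delta$. Both $\cS$ and $\av\cdot\Theta$ are completely positive, so $\|\id\otimes\cS_0\|_{\infty\to\infty}\lesssim1$. Interpolation gives the first claim. It also gives the bound on $\Pi\cS=\Pi\cS_0$ in \eqref{e:contract}.

The left-hand side of \eqref{e:gram} is at most $v\bE|\Tr\sfw B|^2+\|R\|_2\|B\|_2^2$, and $\bE|\Tr\sfw B|^2\le2\|B\|_2^2/K$. This proves \eqref{e:gram}. By duality, $a_y:=\sum_iy_ia_i$ satisfies $\|a_y\|_2^2\lesssim K\gamma$ for every unit vector $y\in\bC^M$. We also have $\|a_y\|\lesssim1$.

We next bound $\cZ(B)$. Let $Y$ be the block column $(Ba_i)_i$. Then
\[
\cZ(B)\cZ(B)^*=(\id\otimes\cS)(YY^*)=v\,\Gamma\otimes\Theta+(\id\otimes\cS_0)(YY^*),\qquad\Gamma_{ik}=\av{Ba_ia_kB^*}.
\]
In particular $\|\cZ(B)\|\lesssim\|B\|$. We have $\|YY^*\|_2=\|\cS(B^*B)\|_2\lesssim\|B\|_4^2$. Moreover $\Tr\Gamma\lesssim K^{-1/2}\|B\|_4^2$, and
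\[
\|\Gamma\|\le K^{-1}\|B\|_4^2\sup_y\|a_y\|_4^2\lesssim\sqrt{\gamma/K}\,\|B\|_4^2 .
\]
It follows that $\|\cZ(B)\|_4^4\lesssim(\delta^2+\sqrt\gamma)\|B\|_4^4$. Interpolation between the exponents $4$ and $\infty$ completes the proof of \eqref{e:contract}.

In \eqref{e:dS} and \eqref{e:dZ} it suffices to bound row norms, because taking adjoints replaces $B$ by $B^*$. The identity $\cS(Ba_lB)=\sum_ia_iB\,\cZ(B)_{il}$ proves \eqref{e:dS}. For \eqref{e:dZ}, we now put $Y=(1\otimes B)\cZ(B)$. Multiplying out the blocks gives
\begin{equation}\label{e:key}
\sum_l\cZ(Ba_lB)\cZ(Ba_lB)^*=(\id\otimes\cS)(YY^*),\qquad(YY^*)_{ik}=B\,\cS(Ba_ia_kB^*)B^* .
\end{equation}
The contribution of $\cS_0$ has $(p/2)$-norm $\lesssim\delta^{4/p}\|Y\|_p^2$. The rest is $v\Gamma\otimes\Theta$ with $\Gamma_{ik}=\av{(YY^*)_{ik}}$, and
\begin{equation}\label{e:ptrace}
\|\Gamma\|\lesssim K^{-1}\|B\|^4\sup_y\|a_y\|_2^2\lesssim\gamma\|B\|^4.
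\end{equation}
Since the dimension is at most $N^4$, this proves \eqref{e:dZ}.
\end{proof}

\subsection{One resolvent}

Put $u=s/\eta=\fL^{-3}$, and define
\[
H'=H+\sqrt s\sum_i\xi_i(A_i-c_i),\qquad X=\sqrt u\sum_i\xi_ia_i,
\]
\[
\fg(z)=\eta\,\Theta^{-1/2}(H'-z)^{-1}\Theta^{-1/2}=(g(z)^{-1}+X)^{-1}.
\]
Then $\partial_l\fg=-\sqrt u\,\fg a_l\fg$ and $\fg(\bar z)=\fg(z)^*$, and
\begin{equation}\label{e:res}
\fg(z_1)-\fg(z_2)=\eta^{-1}(z_1-z_2)\,\fg(z_2)\Theta\fg(z_1).
\end{equation}

The tail bound for Gaussian matrix series \cite{Tro12} shows that $\|X\|\le1/10$ outside an event of probability $2N\exp(-\fL^2/200)$. All our quantities are polynomially bounded, so this event is negligible in the norms $\tn\cdot$. Pointwise bounds below are understood on its complement.

Let $|\Re z-E|\le\eta/4$. If $\Im z\ge\eta/2$, then $\|g(z)\|\le3$, and so $\|\fg(z)\|\le2\|g(z)\|$. For smaller $\Im z$, put $\fg_0=\fg(z_0)$ and expand twice:
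\[
\fg(z)=\fg_0+\frac{z-z_0}\eta\fg_0\Theta\fg_0+\frac{(z-z_0)^2}\eta\fg_0\Theta^{1/2}(H'-z)^{-1}\Theta^{1/2}\fg_0 .
\]
This gives
\begin{equation}\label{e:gnorm}
\|\fg(z)\|\le C\eta/\Im z,\qquad0<\Im z\le\eta/2 .
\end{equation}
We define the deterministic numbers $\bar\mu(z)=\bE\av{\cS\fg(z)}/\av\Theta$ and $\omega(z)=z+s\bar\mu(z)$, and the random matrix $\Sigma(z)=\cS\fg(z)-\bar\mu(z)\Theta$.

\begin{lemma}\label{l:one}
For $|\Re z-E|\le\eta/4$ and $\theta^2\eta\le\Im z\le\eta/2$, we have $\omega\in\cD$, $\Im\omega\gtrsim\eta$, and
\begin{gather*}
\tn{\cZ(\fg)}_p\lesssim b,\qquad\tn\Sigma_p\lesssim\delta,\qquad\|\bE\fg-g(\omega)\|\lesssim\theta^{-C}\delta,\\
|\bar\mu-m_{t+s}(z)|+\tn{\av\fg-m_{t+s}(z)}\lesssim\theta^{-D}\delta .
\end{gather*}
In particular, $\|g(\omega)\|+\|\bE\fg\|\lesssim1$.
\end{lemma}

\begin{proof}
Gaussian integration by parts gives $\bE[X\fg]=-u\bE[\cS(\fg)\fg]$. Since $g(\omega)^{-1}=g(z)^{-1}-u\bar\mu\Theta$, we obtain
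\begin{equation}\label{e:mean}
\bE\fg=g(\omega)+u\,g(\omega)\,\bE[\Sigma\fg].
\end{equation}
Suppose first that $\omega\in\cD$. Let $x_1=\tn{\cZ(\fg)}_p$ and $x_2=\tn\Sigma_p$, and decompose
\[
\cZ(\fg)=\cZ(\bE\fg)+\cZ(\fg-\bE\fg),\qquad\Sigma=\Pi\cS(\bE\fg)+\cS(\fg-\bE\fg).
\]
We bound the means using \eqref{e:mean}, (R3) and \eqref{e:contract}. We bound the fluctuations using \eqref{e:poincare}, \eqref{e:dS} and \eqref{e:dZ}. As $\theta^{-C}N^{4/p}\sqrt\gamma\le b$, the result is
\[
x_1\lesssim b+\theta^{-C}\nu(x_1+x_2),\qquad x_2\lesssim\delta+\theta^{-C}(x_1+\nu x_2).
\]
Recall that $\nu=\theta^{10D}$ and $\delta=\theta^{-D}b$. For $D$ large, these inequalities give $x_1\lesssim b$ and $x_2\lesssim\delta$. The bound on $\bE\fg-g(\omega)$ follows from \eqref{e:mean}. By (R2),
\[
|\bar\mu-m_t(z+s\bar\mu)|+|\bE\av\fg-m_t(z+s\bar\mu)|\lesssim\theta^{-D}\delta .
\]

If $t\ge1$, then $s=\oo(1)$ and $m_t$ is uniformly Lipschitz in the bulk, so the bound on $\bar\mu-m_{t+s}$ follows. If $t=0$, then $s=1$ and $\bar\mu$ approximately solves the quadratic equation for $m_1(z)$. The other root has imaginary part at most a negative constant, while $\Im\bar\mu\ge0$. So the same bound holds. The fluctuation of $\av\fg$ is $\lesssim\theta^{-C}\sqrt\gamma$, by \eqref{e:poincare} and by \eqref{e:gram} applied to $\fg\Theta\fg$.

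It remains to justify that $\omega\in\cD$. This holds for $\Im z=\eta/2$, where (R1) gives $|s\bar\mu|\le C\eta/\fL$. Whenever it holds, the bound on $\bar\mu-m_{t+s}$ places $\omega$ in the interior of $\cD$, with $\Im\omega\gtrsim\eta$. Since $\omega$ is continuous, the conclusion extends down each vertical segment.
\end{proof}

\subsection{Change of frame}\label{s:change}

A prime will denote an object in the frame of $H'$ at $z_0'=E+\ri\theta\eta$. Thus $K'=\theta K$. Put
\[
J=\theta^{-1/2}\Theta'^{1/2}\Theta^{-1/2},\qquad\cJ B=JBJ^*,\qquad\tilde a_i=\sqrt\theta\,\cJ a_i .
\]
Let $\tilde\cS$ and $\tilde\cZ$ be the maps built from the $\tilde a_i$. The definitions give
\begin{equation}\label{e:change}
\begin{gathered}
\Theta'=\theta\cJ\Theta,\qquad J^*g'J=\fg,\qquad a_i'=\Pi'\tilde a_i,\qquad\sfw'=\sqrt\theta\,\Pi'\cJ\sfw,\\
\tilde\cS=\theta\cJ\cS\cJ^*,\qquad\tilde\cZ(g')=\theta(\id\otimes\cJ)\cZ(\fg).
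\end{gathered}
\end{equation}

Let $\cY_1$ and $\cY_2$ consist of the numbers $2^k\theta\eta$ and $\frac32\cdot2^k\theta\eta$, respectively, with $k\ge0$, that do not exceed $\eta/2$. Define
\[
L_r=\log N+\sum_{y\in\cY_r}\Im\fg(E+\ri y)\quad(r=1,2),\qquad\cK B=L_1BL_2 .
\]
For real $x$ we have $|x-\ri y|^{-1}\le C\sum_{k\ge0}\Im(x-\ri2^ky)^{-1}$. We apply this to $J^*J=\eta\Theta^{-1/2}|H'-z_0'|^{-1}\Theta^{-1/2}$. The terms with $y>\eta/2$ have norm at most $C\min(1,N/y)$. Together with \eqref{e:gnorm}, this gives
\begin{equation}\label{e:dom}
J^*J\le CL_r,\qquad\|L_r\|\le C/\theta,\qquad\cJ^*\cJ\le C\cK .
\end{equation}

We can now check (R1)--(R3) in the new frame. All bounds in the rest of this subsection hold with overwhelming probability. By Lemma \ref{l:one}, $\|\cS\fg\|+|\av\fg|\le C$ and $\av{\Theta'}'=\Im\av{\fg(z_0')}\gtrsim1$. Hence
\begin{equation}\label{e:R1}
\|\tilde\cS(1)\|\le C\|\cS L_1\|\le C(1+\|\cS(1)\|)\log N,\qquad\av1'=\av{J^*J}\le C(1+\av1)\log N .
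\end{equation}
Write $a_i'=\tilde a_i-d_i\Theta'$, so that $c'=c+\sqrt{\theta\eta}\,d$. Applying \eqref{e:gram} to $J^*\Theta'J$ gives
\begin{equation}\label{e:d}
|d|\lesssim\theta^{-C}\sqrt\gamma .
\end{equation}
Passing from $\tilde a_i$ to $a_i'$ therefore changes each of $\tilde\cS$, $\tilde\cS(1)$, $\tilde\cS g'$, $\tilde\cZ(g')$ and $\sum\tilde a_i\otimes\tilde a_i$ by $\lesssim\theta^{-C}\sqrt\gamma$ in operator norm. By \eqref{e:change}, $\av{g'}'=\av\fg$ and $\tilde\cS g'=\bar\mu\Theta'+\theta\cJ\Sigma$. Since $\theta\|J\|^2\le C$, for $z\in\cD'$ we obtain
\begin{equation}\label{e:R23}
\begin{aligned}
\|\cZ'(g')\|_p&\lesssim\|\cZ(\fg)\|_p+\theta^{-C}N^{4/p}\sqrt\gamma,\\
|\mu'-\bar\mu|+\|\Pi'\cS'g'\|_p&\lesssim\|\Sigma\|_p+\theta^{-C}N^{4/p}\sqrt\gamma .
\end{aligned}
\end{equation}
By Lemma \ref{l:one}, the right-hand sides are $\lesssim b$ and $\lesssim\delta$, respectively.

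\subsection{Two resolvents}

The bound $\theta\|J\|^2\le C$ is too crude for (R4) and (R5). The next lemma shows that, on average, $\cJ$ is large in only one direction.

\begin{lemma}\label{l:two}
There is a deterministic linear map $B\mapsto B^\circ=B-\varphi(B)\Theta$, with $\Theta^\circ=0$ and $|\varphi(B)|\lesssim K^{-1/2}\|B\|_2$, such that
\begin{equation}\label{e:two}
\|\bE\cK B^\circ\|_2\lesssim\|B\|_2,\qquad\|\bE\cK\|\lesssim\theta^{-1}.
\end{equation}
If $\beta=2$, then also $\|\bE[L_1\otimes L_2]\|\lesssim1$.
\end{lemma}

\begin{proof}
Let $\omega_*=\omega(z_0')$, and set $\varphi(B)=\Tr(B\Im g(\omega_*))/\Tr(\Theta\Im g(\omega_*))$. The denominator is $\gtrsim K$ by (R2), and $\|\Im g(\omega_*)\|_2\lesssim\sqrt K$. This gives the bound on $\varphi$.

The terms of $\cK$ with at most one resolvent are bounded by Lemma \ref{l:one}. For the others, take $y_r\in\cY_r$ and $z_r=E\pm\ri y_r$, with any signs. Then $|z_1-z_2|\ge(y_1+y_2)/7$. We write $\fg_r$, $\omega_r$, $\Sigma_r$ for the values at $z_r$, defined by conjugation in the lower half-plane. Integration by parts as in \eqref{e:mean} gives
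\[
\bE[\fg_1B\fg_2]=g(\omega_1)\Big(B\,\bE\fg_2+u\bE[\Sigma_1\fg_1B\fg_2]+u\bE[\cS(\fg_1B\fg_2)\fg_2]\Big).
\]
Insert $\cS=v\av\cdot\Theta+\cS_0$ in the last term. By \eqref{e:poincare} and \eqref{e:gram}, the fluctuation of $\av{\fg_1B\fg_2}$ is $\lesssim\theta^{-C}\sqrt{\gamma/K}\|B\|_2$. Using Lemma \ref{l:one} and then \eqref{e:res}, we find
\begin{equation}\label{e:ladder}
\|\bE[\fg_1B\fg_2]\|_2\lesssim\|B\|_2+\sqrt K\,|\bE\av{\fg_1B\fg_2}|=\|B\|_2+\frac{\eta\,|\Tr B(\bE\fg_1-\bE\fg_2)|}{\sqrt K\,|z_1-z_2|}.
\end{equation}

The matrix $\bE\fg_1-\bE\fg_2-g(\omega_1)+g(\omega_2)$ has operator norm $\lesssim\theta^{-C}\delta$. By \eqref{e:res} and the same identity for $g$, its trace norm is $\lesssim\theta^{-C}K$. Its Hilbert--Schmidt norm is therefore at most $\theta\sqrt K$, and we may replace $\bE\fg_r$ by $g(\omega_r)$ in \eqref{e:ladder}. As $\|g(\omega_1)-g(\omega_2)\|_2\lesssim\sqrt K$, the second bound in \eqref{e:two} follows.

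For $y\in\cY_1\cup\cY_2$, Lemma \ref{l:one} gives $|\omega(E+\ri y)-\omega_*|\lesssim y$. So $g(\omega_r)$ differs from $g(\omega_*)$ or $g(\omega_*)^*$ by $\lesssim\sqrt K y_r/\eta$ in Hilbert--Schmidt norm. By construction, $\Tr B^\circ g(\omega_*)=\Tr B^\circ g(\omega_*)^*$. Hence
\[
|\Tr B^\circ(g(\omega_1)-g(\omega_2))|\lesssim\sqrt K\,\|B\|_2\,(y_1+y_2)/\eta ,
\]
which proves the first bound in \eqref{e:two}.

For $\beta=2$, the same integration by parts gives
\[
\bE[\fg_1\otimes\fg_2]=(g(\omega_1)\otimes1)\,\bE\Big[1\otimes\fg_2+u\,\Sigma_1\fg_1\otimes\fg_2+u(1\otimes\fg_2)\Big(\sum_ia_i\otimes a_i\Big)(\fg_1\otimes\fg_2)\Big].
\]
Its norm is $\lesssim1$ by (R4) and Lemma \ref{l:one}.
\end{proof}

\subsection{Expansion in the new frame}

\begin{lemma}\label{l:exp}
With overwhelming probability, $\|\Pi'\cS'\|\lesssim\sqrt\theta\,\|\Pi\cS\|+\theta^{-C}b$. If $\beta=2$, then also
\[
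\Big\|\sum_ia_i'\otimes a_i'\Big\|\lesssim\theta\Big\|\sum_ia_i\otimes a_i\Big\|+\theta^{-C}b .
\]
\end{lemma}

\begin{proof}
Let $YB=(\cS B)^\circ$. Then $\|Y\|\lesssim\|\Pi\cS\|$. Since $\Pi'\cJ\Theta=0$, \eqref{e:change} gives $\Pi'\tilde\cS=\theta\,\Pi'\cJ Y\cJ^*$. For $x>0$, let $Q_1$ and $Q_2$ be the projections onto the left and right singular vectors of $Y$ with singular values above $x$. Then
\begin{equation}\label{e:split}
\|\Pi'\tilde\cS\|\le\theta\|\cJ Q_1\|\,\|Y\|\,\|\cJ Q_2\|+Cx/\theta .
\end{equation}

We show that $Q_r\cK Q_r$ concentrates. Identify the map $B\mapsto B_1BB_2$ with $B_1\otimes B_2^\top$. The self-adjoint map $\partial_l\cK$ is a linear combination of $\OO(\log N)$ terms of the form $\fg a_l\fg\otimes L_2^\top$ or $L_1\otimes(\fg a_l\fg)^\top$. For the first type,
\begin{equation}\label{e:cross}
(a_l\fg\otimes L_2^\top)\,\cS=\sum_i(1\otimes L_2^\top a_i^\top)(\cZ(\fg)_{il}\otimes1).
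\end{equation}
As a row indexed by $l$, this has operator norm $\lesssim\theta^{-1}\|\cZ(\fg)\|$. The second type is the same, with the transpose of $\cZ(\fg)$. By \eqref{e:gram}, the row $((\partial_l\cK)\Theta)_l$ has norm $\lesssim\theta^{-C}\sqrt{K\gamma}$.

Now $Y=\cS-\varphi(\cS\,\cdot\,)\Theta$, and $Y^*$ is $\cS$ composed on the right with a map of norm $\lesssim1$. Moreover $Q_1=YT_1$ and $Q_2=Y^*T_2$, where $\|T_r\|\le1/x$. Therefore \eqref{e:poincare} and the bound $\tn{\cZ(\fg)}_\infty+\sqrt\gamma\lesssim b$ give
\[
\tn{Q_r(\cK-\bE\cK)Q_r}_\infty\lesssim\theta^{-C}b/x .
\]
Choose $x=\theta^{-C}b$. Every $B$ in the range of $Q_1$ satisfies $B=B^\circ$. So \eqref{e:dom} and \eqref{e:two} give $\|\cJ Q_1\|^2\lesssim1$ and $\|\cJ Q_2\|^2\lesssim1/\theta$. Substituting into \eqref{e:split} and using \eqref{e:d} proves the first claim.

For the second claim, take $Y=\sum_ia_i\otimes a_i$, and replace $\cJ$ and $\cK$ by $J\otimes J$ and $L_1\otimes L_2$. Identity \eqref{e:cross} holds without the transposes. By the last assertion of Lemma \ref{l:two}, both norms $\|(J\otimes J)Q_r\|$ are now $\lesssim1$.
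\end{proof}

\subsection{The covariance in the new frame}

\begin{lemma}\label{l:R}
With overwhelming probability, $\|R'\|_2\lesssim\theta\|R\|_2+\theta^{-C}\delta$.
\end{lemma}

\begin{proof}
By \eqref{e:change}, $\tilde\cS=v\av\cdot'\Theta'+\theta\cJ\cS_0\cJ^*$. With \eqref{e:d}, this gives $|v'-v|\lesssim\theta^{-C}\delta$. By \eqref{e:wick}, $\|\bE_W[\sfw'\otimes\sfw']\|_2\lesssim1$. Put
\[
R^\circ=\sum_ia_i^\circ\otimes a_i^\circ-v\,\bE_W[\sfw^\circ\otimes\sfw^\circ],
\]
so that $\|R^\circ\|_2\lesssim\|R\|_2$. Then
\[
R'=\theta(\Pi'\cJ\otimes\Pi'\cJ)R^\circ+(v-v')\bE_W[\sfw'\otimes\sfw'].
\]
By \eqref{e:dom}, it suffices to prove that $F:=(R^\circ,(\cK\otimes\cK)R^\circ)$ satisfies $F\lesssim\|R\|_2^2+\theta^{-C}\delta^2$.

\medskip\noindent
\emph{Step 1. Contractions of $R^\circ$.} We claim that
\begin{equation}\label{e:contr}
\Big\|\sum_ia_i^\circ Ba_i^\circ-v\,\bE_W[\sfw^\circ B\sfw^\circ]\Big\|_2\lesssim\delta\|B\|_2 .
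\end{equation}
By \eqref{e:gram}, $\sum_i|\varphi(a_i)|^2\lesssim\gamma$. So the first term differs from $v\av B\Theta$ by $\lesssim\delta\|B\|_2$. For the second term, let $\sfw_0=\eta^{-1/2}\Theta^{1/2}W\Theta^{1/2}$. Then $\sfw^\circ=\sfw_0-\varphi(\sfw_0)\Theta$, and $\bE|\varphi(\sfw_0)|^2\lesssim K^{-2}$. By \eqref{e:wick}, $\bE[\sfw_0B\sfw_0]=\av B\Theta+\sigma_\beta\Theta B^\sharp\Theta/K$. Since $1/K\le\delta$, the claim follows.

\medskip\noindent
\emph{Step 2. The mean of $F$.} Lemma \ref{l:two} gives $(R^\circ,(\bE\cK\otimes\bE\cK)R^\circ)\lesssim\|R\|_2^2$. We compute the difference from $\bE F$ by \eqref{e:cov}. It is an average of linear combinations of $\OO((\log N)^2)$ terms $(T_1R^\circ,\cC T_2R^\circ)$. Here each $T_r$ multiplies the two tensor factors, on the left and on the right, by matrices of norm $\lesssim\theta^{-C}$. The map $\cC$ sends $B\otimes B'$ to one of
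\[
\sum_lBa_l\otimes a_lB',\qquad\sum_la_lB\otimes B'a_l,\qquad\sum_la_lB\otimes a_lB',\qquad\sum_lBa_l\otimes B'a_l .
\]

In the first case, $\cC$ acts as $\cS^\top$ on the two inner matrix indices. Up to an error of norm $2\delta$, it is a rank-one operator of norm $\lesssim1$ on these indices. The rank-one part depends on each copy of $R^\circ$ only through a contraction \eqref{e:contr} with $\|B\|_2\lesssim\theta^{-C}$. So the term is $\lesssim\theta^{-C}(\delta\|R\|_2^2+\delta^2)$. The second case follows by exchanging the two tensor factors.

For $\beta=2$, the last two maps have norm at most $\delta$, by (R4). For $\beta\in\{1,4\}$, the isometry $\id\otimes\sharp$ fixes $R^\circ$ and turns them into the first two. Thus $\bE F\lesssim\|R\|_2^2+\theta^{-C}\delta^2$ in all cases.

\medskip\noindent
\emph{Step 3. Concentration.} Let $U,U'$ be unit vectors in a space $\bC^d\otimes\bC^N$. By Lemma \ref{l:prep},
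\[
\sum_l|U^*(1\otimes a_l)U'|^2=U^*(\id\otimes\cS)(U'U'^*)U\lesssim\delta+K^{-1}.
\]
The derivative $\partial_lF$ is a linear combination of $\OO(\log N)$ terms in which $a_l$ or $a_l^\top$ acts on one of the four indices. Hence $\sum_l|\partial_lF|^2\lesssim\theta^{-C}\delta\|R\|_2^4$, and \eqref{e:poincare} gives $\tn{F-\bE F}\le\|R\|_2^2$.
\end{proof}

\subsection{Proof of Proposition \ref{p:step}}

\begin{proof}
Fix $E\in I$ and $z\in\cD'$. With overwhelming probability, the increment has norm at most $(\log N)^2$. So (R1) at level $j+1$ follows from \eqref{e:R1} and \eqref{e:d}.

By Lemma \ref{l:one}, \eqref{e:d}, \eqref{e:R23} and Lemma \ref{l:exp}, conditions (R2)--(R4) hold in the new frame with $\lesssim$ in place of $\le$, and with the old values of $b$ and $\delta$. Since $K'\sqrt\gamma\ge\theta N^{3\kappa}$, we have $\theta^{-C}\delta\le K'\gamma$. Lemma \ref{l:R} then gives $\|R'\|_2\lesssim K'\gamma$. At level $j+1$, the value of $\gamma$ is larger by a factor of at least $\fL^D$. For $D$ large, this absorbs all implicit factors with room to spare.

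It remains to restore the scalar part of the increment. The frame of $H'$ at $E+\ri\theta\eta$ coincides with the frame of $H+\sqrt s\sum_i\xi_iA_i$ at $\tilde E+\ri\theta\eta$, where
\[
\tilde E=E+\sqrt s\sum_ic_i(E)\xi_i,
\]
after translating $z$ by $\tilde E-E$. By (R2), $|\tilde E-E|\lesssim b$ with overwhelming probability. The resulting change in $m_{t+s}(z)$ is within the error allowed in (R2).

Finally, take a union bound over $E$ and $z$ in nets of mesh $N^{-C}$, with $C$ large. The map $E\mapsto\tilde E$ and all the quantities in Definition \ref{d:reg} have polynomial Lipschitz constants. So the points $\tilde E$ form a fine net of the shortened interval, and the estimates extend to all of it.
\end{proof}

\section{The initial scale for the SYK model}\label{s:syk}

In this section we prove Proposition \ref{p:syk}. Put $\alpha=q/n$, $M=\binom nq$ and $\eta=N^{-\varepsilon}$. The assumption on $q$ gives $\alpha^4\gg\varepsilon$ and $1/\alpha\lesssim1$. We work on $\cH_+$; the other sector is identical.

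We start from the frame of the zero matrix at $\ri$. In this frame $\Theta=1$, $K=N$, $\av\cdot=\tau$, $a_S=A_S$ and $\cS(1)=1$. The strings $\chi_T$ with $|T|$ even, taking one from each complementary pair, form an orthonormal basis for $\tau$. In particular, \eqref{e:gram} holds with $2/M$ in place of $\gamma$. Since $\chi_S\chi_T=(-1)^{|S\cap T|}\chi_T\chi_S$ for $|S|=q$,
\[
\cS(\chi_T)=k(|T|)\chi_T,\qquad k(|T|)=\bE_S(-1)^{|S\cap T|},\qquad k(n-w)=k(w),
\]
where $S$ is a uniform set of size $q$.

\begin{lemma}\label{l:kraw}
For $1\le w\le n-1$ we have $|k(w)|\le1-\alpha$. There is an absolute constant $c_0>0$ such that $\delta_0=N^{-c_0\alpha^2}$ satisfies $\delta_0\ge M^{-1/24}$ and $\|\cZ(1)\|\le\delta_0$. Moreover, for $r\ge4$ and every matrix $B\ge0$ on $\bC^M\otimes\cH_+$,
\begin{equation}\label{e:sse}
\|(\id\otimes\cS)B\|_{r/2}\lesssim\delta_0^{4/r}\|B\|_{r/2}+N^{8/r}M^{3/4}\|(\id\otimes\tau)B\| .
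\end{equation}
\end{lemma}

\begin{proof}
The number $Mk(w)$ is the coefficient of $x^q$ in $(1-x^2)^w(1+x)^{n-2w}$. We apply Cauchy's estimate on $|x|=\alpha/(1-\alpha)$ and use $M\alpha^q(1-\alpha)^{n-q}\ge1/(n+1)$. This gives
\begin{equation}\label{e:kraw}
|k(w)|\le(n+1)\big(\alpha^2+(1-\alpha)^2\big)^w\le(n+1)e^{-\alpha w},\qquad w\le n/2 .
\end{equation}
This proves the first claim for $2\alpha^{-1}\log n\le w\le n/2$. For smaller $w$, compare sampling with and without replacement. This gives $k(w)=(1-2\alpha)^w+\OO(w^2/n)$, and the error is $\oo(\alpha)$.

The bound $\delta_0\ge M^{-1/24}$ follows from $M\ge2^q$ when $c_0$ is small. Next, $\cZ(1)$ has blocks $M^{-1}(-1)^{|S\cap S'|}\chi_S\chi_{S'}$. Its norm equals that of the scalar matrix $[M^{-1}(-1)^{|S\cap S'|}]$. The trace of the fourth power of this matrix is $\bE\,k(|S\triangle S'|)^2$, with $S,S'$ independent. By Hoeffding's inequality, $\alpha n/2\le|S\triangle S'|\le3n/4$ except with probability $2e^{-q/8}$. So \eqref{e:kraw} gives $\|\cZ(1)\|\le\delta_0$ for small $c_0$.

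We turn to \eqref{e:sse}. At most $(10e/\alpha)^{q/10}\le\alpha^{-2q/3}\le M^{2/3}$ basis strings have $\min(|T|,n-|T|)\le q/10$. For all the others, \eqref{e:kraw} gives $|k(|T|)|\le\delta_0$. Let $Q=\sum_TQ_T\otimes\chi_T$ be a projection, with phases chosen so that the $\chi_T$ are Hermitian. Then $-Q_\emptyset\le Q_T\le Q_\emptyset$, and so $\|Q_T\|_2^2\le\|Q_\emptyset\|_2^2\le\|Q_\emptyset\|\Tr Q/N$. Consequently
\[
\|(\id\otimes\cS)Q\|_2^2\le\big(\delta_0^2+M^{2/3}\|Q_\emptyset\|\big)\Tr Q .
\]
Suppose that $\|Q_\emptyset\|\le M^{-3/4}$. Since $\|(\id\otimes\cS)Q\|\le1$, we obtain $\|(\id\otimes\cS)Q\|_{r/2}\le2\delta_0^{4/r}\|Q\|_{r/2}$.

Now put $x=M^{3/4}\|(\id\otimes\tau)B\|$. The spectral projections of $B$ onto the intervals $(2^lx,2^{l+1}x]$, $l\ge0$, are bounded by $B/x$, so the last estimate applies to them. Only $\OO(\log N)$ of them are nonzero. The part of $B$ below $x$ contributes at most $N^{8/r}x$. Positivity of $\id\otimes\cS$ gives \eqref{e:sse}.
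\end{proof}

\begin{proof}[Proof of Proposition \ref{p:syk}]
Let $G=(H_{\rm SYK}-z)^{-1}$, with $\Re z$ in the bulk and $\eta^2\le|\Im z|\le1$. Call a quantity \emph{negligible} if it is $\OO(\eta^C)$ for every fixed $C$.

\medskip\noindent
\emph{Step 1. One resolvent.} Conjugation by an even string changes only the signs of the $\xi_S$. Hence the expectation of any function of $H_{\rm SYK}$ is scalar on each sector. Write $\bE G=\bar\mu$.

Choose $r=8/(c_0\alpha^2)$, so that $N^{4/r}=\delta_0^{-1/2}$. We repeat the proof of \eqref{e:dZ}, now applying \eqref{e:sse} to \eqref{e:key} and using \eqref{e:ptrace} with $2/M$ in place of $\gamma$. Together with \eqref{e:poincare}, this gives
\[
\tn{\cZ(G)}_r\lesssim\eta^{-C}\big(\delta_0^{1/2}+\delta_0^{2/r}\tn{\cZ(G)}_r\big).
\]
The factor $\delta_0^{2/r}=N^{-c_0^2\alpha^4/4}$ is negligible, because $\alpha^4\gg\varepsilon$. Hence $\tn{\cZ(G)}_\infty$ is negligible. By \eqref{e:poincare} and \eqref{e:dS}, so is $\tn{\cS(G)-\bar\mu}_\infty$.

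Integration by parts gives $1+z\bar\mu+\bE[\cS(G)G]=0$. It follows that $\bar\mu-m_1(z)$ is negligible. So is $\tn{\tau(G)-m_1(z)}$, since $\tau(G)=\tau(\cS G)$.

\medskip\noindent
\emph{Step 2. Two resolvents.} Let $\cF B=\bE[G(z_1)BG(z_2)]$, where $B$ maps $\cH_+$ or $\cH_-$ into $\cH_+$. Integration by parts gives
\[
-z_1\cF B-\bE[\cS(G(z_1))G(z_1)BG(z_2)]-\bE[\cS(G(z_1)BG(z_2))G(z_2)]=B\,\bE G(z_2).
\]
In the third term, we replace the last factor by its mean. By \eqref{e:cov}, the error is an average of products of the row $((1\otimes\partial_lG(z_2)^\top)\cS)_l$ with a column of norm $\lesssim\eta^{-C}$. As in \eqref{e:cross}, this row has norm $\lesssim\eta^{-C}\|\cZ(G(z_2))\|$. Therefore, up to a map of negligible norm,
\[
\cF=m_1(z_1)m_1(z_2)(1+\cS\cF).
\]

Recall that $|m_1|\le1$. By Lemma \ref{l:kraw}, $\|\cS\|\le1-\alpha$ on the traceless matrices on $\cH_+$. The same bound holds on the maps $\cH_-\to\cH_+$, which are spanned by the odd strings. The map $\cF$ preserves both spaces, since $\bE[G(z_2)G(z_1)]$ is scalar. So $\|\cF\|\lesssim1$ on both. The resolvent identity gives $\|\cF1\|\le C/|z_1-z_2|$.

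For $n\equiv2,6$ modulo $8$, the map $x\otimes y\mapsto x(\cT y)^*$ identifies $\cH_+\otimes\cH_+$ with the maps $\cH_-\to\cH_+$. It carries $\bE[G(z_1)\otimes G(z_2)]$ to $\cF$.

\medskip\noindent
\emph{Step 3. Change of frame.} We pass to the frame of $H_{\rm SYK}$ at $E+\ri\eta$ as in Section \ref{s:change}. Now $\fg=G$, $J=|H_{\rm SYK}-E-\ri\eta|^{-1/2}$, the ratio $\theta$ is replaced by $\eta$, and $\gamma$ is replaced by $2/M$. By Step 1, the estimates \eqref{e:R1}--\eqref{e:R23} give (R1). They also show that the left-hand sides in (R2) and (R3) are at most $N^{4/p}$ times a negligible quantity. They are therefore smaller than $b\ge N^{\kappa-\varepsilon/8}$.

Step 2 gives the conclusions of Lemma \ref{l:two}, with $\varphi=\tau$. The proof of Lemma \ref{l:exp} uses these conclusions, \eqref{e:gram} and the bound on $\cZ(\fg)$, but it does not require $\|\Pi\cS\|$ to be small. It thus shows that the left-hand sides in (R4) are $\lesssim\sqrt\eta=N^{-\varepsilon/2}$, which suffices.

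For (R5), the crude bound
\[
\|R'\|_2\lesssim1+\eta^{-1}\Big\|\sum_SA_S\otimes A_S\Big\|_2\lesssim1+\eta^{-1}NM^{-1/2}
\]
is enough, because the right-hand side of (R5) is at least $N^{1-5\varepsilon/4}$. A net argument gives uniformity in $E$ and $z$.
\end{proof}

\end{document}
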